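\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sL}{\mathcal L}
\newcommand{\sU}{\mathcal U}
\newcommand{\sX}{\mathcal X}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ddb}{i\partial\bar\partial}
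\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}

\title{Stein canonical extensions and nef tangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Greb--Wong and H\"oring--Peternell that a compact K\"ahler manifold has a Stein canonical extension if and only if its tangent bundle is nef. A plurisubharmonic exhaustion of one canonical extension already forces nefness. The last step uses the recent theorem of Jiang and Li on convex rationally connected varieties.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

A K\"ahler class $\alpha \in H^1(M,\Omega_M)$ on a compact K\"ahler manifold $M$ is the class of an exact sequence
$$
0 \to \sO_M \to V^\alpha \to T_M \to 0 .
$$
The affine bundle $Z_M = Z_M^\alpha := \PP(V^\alpha)\setminus \PP(T_M)$ is the {\it canonical extension} studied by Greb and Wong \cite{GW20}. H\"oring and Peternell turned a question of theirs into the following conjecture.

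\begin{conjecture} \cite[Conj.1.1]{HP21} \label{conj}
The manifold $Z_M$ is Stein if and only if $T_M$ is nef.
\end{conjecture}

Extending special cases from \cite{GW20, HP21}, M\"uller \cite[Thm.0.2]{Mul22} proved the ``if'' part, granted that a nef tangent bundle on a Fano manifold is big. Much less is known about the converse. The main theorem of \cite{HP21} implies that $T_M$ is pseudoeffective when $Z_M$ is Stein. In that paper the converse is established for non-uniruled projective manifolds of dimension at most three, and for projective surfaces other than irrational ruled surfaces. Ruled surfaces over curves of genus at least two are settled in \cite{Mul22}, and Fano threefolds with affine $Z_M$ in \cite{HP22}.

We prove the conjecture in every dimension, under a weaker hypothesis. A complex manifold is {\it weakly $1$-complete} if it has a smooth plurisubharmonic exhaustion function.

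\begin{theorem} \label{thm:main}
For a compact K\"ahler manifold $M$ the following are equivalent:
\begin{enumerate}[\rm (1)]
\item $T_M$ is nef;
\item $Z_M^\alpha$ is Stein for every K\"ahler class $\alpha$;
\item $Z_M^\alpha$ is weakly $1$-complete for some K\"ahler class $\alpha$.
\end{enumerate}
\end{theorem}

For projective $M$ it follows, by \cite[Prop.4.2]{GW20} and \cite[Thm.1.2]{HP21}, that the algebraic variety $Z_M$ is affine exactly when $T_M$ is nef and big.

\subsection{The structure of $M$}

Most of the paper is devoted to the next statement.

\begin{theorem} \label{thm:structure}
Let $M$ be a compact K\"ahler manifold such that $Z_M$ is weakly $1$-complete for some K\"ahler class. Then:
\begin{enumerate}[\rm (a)]
\item every nef and big $(1,1)$-class on $M$ is K\"ahler, and every pseudoeffective class is nef;
\item every rational curve on $M$ is free;
\item a finite \'etale cover of $M$ admits a holomorphic submersion onto a complex torus, whose fibres are rationally connected projective manifolds on which every rational curve is free.
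\end{enumerate}
\end{theorem}

In particular $M$ is an \'etale quotient of a torus if it is not uniruled, as predicted in \cite[Conj.1.11]{HP21}. To pass from Theorem \ref{thm:structure} to Theorem \ref{thm:main} we apply (a) to a power of $M$, and we use the following result from a recent preprint of Jiang and Li. It enters only in Section \ref{sec:flag}, so Theorem \ref{thm:structure} does not depend on it.

\begin{theorem} \cite[Thm.37.1]{JL26} \label{thm:JL}
A rationally connected projective manifold on which every rational curve is free is rational homogeneous.
\end{theorem}

\subsection{The symplectic structure}

A smooth hypersurface with Stein complement need not have nef normal bundle \cite[Prop.1.4]{HP21}, so some special feature of $Z_M$ must be used. We use its symplectic structure, in two ways.

As a real manifold $Z_M$ is the cotangent bundle of $M$, and functions on $M$ define real Lagrangian submanifolds. This point of view is due to Semmes and Donaldson \cite{Sem92, Don02}. We observe that the Hamiltonian flow of a plurisubharmonic function cannot decrease the number of positive eigenvalues of the Levi form of a generating function. Viterbo's minimax \cite{Vit92} produces critical points of large Morse index, and we compare index and Levi form in the manner of Andreotti and Frankel \cite{AF59}. This excludes negatively embedded subvarieties (Theorem \ref{thm:negative}), and is the main tool for (a) and (c). For (b) we degenerate a complex Lagrangian variety of holomorphic discs in $Z_M$, and find discs that violate the maximum principle.

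\subsection{Future directions}

Theorem \ref{thm:JL} contains the Campana--Peternell conjecture, which is much more than the statement of Theorem \ref{thm:main} seems to require.

\begin{problem}
Deduce the nefness of $T_M$ from Theorem \ref{thm:structure} without classifying the fibres.
\end{problem}

\section{Preliminaries}

Manifolds are connected, and $\PP(E)$ is the bundle of hyperplanes in $E$. We refer to \cite{DPS94} for nef vector bundles and to \cite{Deb01} for rational curves. A rational curve is a non-constant map $f:\PP^1\to M$, and it is free if $f^*T_M$ is nef.

\begin{notation}
Throughout, $M$ is compact K\"ahler of dimension $n$, and $\omega$ is a K\"ahler form in the class $\alpha$. We write $n_+$ for the number of positive eigenvalues of a quadratic form, a Hermitian form or a real $(1,1)$-form.
\end{notation}

\begin{setup} \label{setup:Z}
Let $\omega_0$ be any closed real $(1,1)$-form in the class $\alpha$, written locally as $\ddb \varrho$. The bundle of $(1,0)$-covectors $\xi$ on $M$ has a complex structure for which the maps $(x,\xi)\mapsto (x,\xi-\partial\varrho(x))$ to $\Omega_M$ are holomorphic. This is an $\Omega_M$-torsor whose class is a non-zero multiple of $\alpha$, so it is biholomorphic to $Z_M$. Taking $(1,0)$-parts identifies the real cotangent bundle $T^*M$ with $Z_M$.

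For a holomorphic map $u$ from a Riemann surface to $M$, put $a_u:=\bar\partial(\partial\varrho\circ u)$. This is a global $(0,1)$-form with values in $u^*\Omega_M$. The holomorphic lifts of $u$ to $Z_M$ are the smooth sections $\xi$ of $u^*\Omega_M$ with $\bar\partial\xi=a_u$.
\end{setup}

Weak $1$-completeness of $Z_M$ is inherited by finite \'etale covers of $M$. It is also inherited by the powers $M^k$, since $Z_{M^k}=(Z_M)^k$ for the product class.

We now recall generating functions. Let $Q$ be a closed real manifold. A function $F(y,e)$ on $Q\times\R^l$ is {\it quadratic at infinity} if $F-q(e)$ is independent of $e$ outside a compact set, where $q$ is a non-degenerate quadratic form. In a family of such functions, $q$ and the compact set are fixed.

\begin{theorem} \cite{Sik87, The99} \label{thm:sikorav}
Let $v$ be a smooth function on $Q$, and let $H$ be a compactly supported smooth function on $T^*Q$. Let $\Phi_t$ be the flow of $\dot y=-\partial_\eta H$, $\dot\eta=\partial_yH$. Then there is a smooth family $S(t,y,e)$, $0\le t\le1$, of functions quadratic at infinity, with $S(0,y,e)=v(y)+q(e)$, having the following property. For each $t$, zero is a regular value of $\partial_eS$, and $(y,e)\mapsto(y,\partial_yS)$ maps $\{\partial_eS=0\}$ diffeomorphically onto $\Phi_t(\operatorname{graph} dv)$.
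\end{theorem}

The usual statement has $v=0$, and one reduces to it by translating by $dv$. On $\{\partial_eS=0\}$ the difference $\partial_tS-H(y,\partial_yS)$ depends only on $t$, and we normalise $S$ so that it vanishes. Then
\begin{equation} \label{eq:HJ}
\partial_tS=H(y,\partial_yS)+\sum_m\kappa_m\,\partial_{e_m}S
\end{equation}
everywhere, with smooth real functions $\kappa_m$. Differentiating \eqref{eq:HJ} shows that the vector field
$$
\sX:=\partial_t-\partial_\eta H\cdot\partial_y-\sum_m\kappa_m\partial_{e_m}
$$
is tangent to the compact manifold $\{\partial_eS=0\}$, and that its integral curves in this manifold map to the trajectories of $H$. We call these curves {\it characteristics}.

For $F$ quadratic at infinity, let $c(F)$ be the minimax value attached to the fundamental class of $Q$ modulo $2$ \cite{Vit92}. It is a critical value of $F$, it is $1$-Lipschitz for the supremum norm, and $c(v+q)=\max v$. If $F$ is a Morse function, then $c(F)$ is attained at a critical point of index $\dim Q+\operatorname{ind}q$, that is, at one where $n_+(\operatorname{Hess}F)=n_+(q)$.

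\begin{lemma} \label{lem:minimax}
Let $F_a$, $0\le a\le1$, be a smooth family of functions quadratic at infinity. Then for some $a$ the function $F_a$ has a critical point at which
$$
n_+(\operatorname{Hess}F_a)\le n_+(q)\qquad\text{and}\qquad \partial_aF_a\ge c(F_1)-c(F_0).
$$
Moreover, if $\partial_aF_a\ge -C$ at all critical points of all $F_a$, then $c(F_1)\ge c(F_0)-C$.
\end{lemma}

\begin{proof}
All critical points lie in the interior of a compact set $K$. Choose a finite-dimensional space of compactly supported functions whose differentials generate the cotangent spaces along $K$. By the theorems of Sard and Fubini, for almost every small $g$ in this space, $F_a+g$ is a Morse function for almost every $a$. Near such an $a$ the finitely many critical points vary smoothly. Hence for almost every $a$ the derivative of the Lipschitz function $c(F_a+g)$ is the value of $\partial_aF_a$ at a critical point with $n_+=n_+(q)$. For one of these $a$ it is at least $c(F_1+g)-c(F_0+g)$. Letting $g\to0$ gives the first statement. The second follows by applying the first to $F_{1-a}$.
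\end{proof}

\section{Negative subvarieties}

\subsection{General results}

Suppose that an open part of $Q$ has complex coordinates $z$, and write covectors as $\eta=\sum(\xi_jdz_j+\bar\xi_jd\bar z_j)$. Let $\partial_\mu$ run through the vector fields $\partial/\partial z_j$ and $\partial/\partial e_m$, and let $\bar\partial_\mu$ be the conjugate of $\partial_\mu$. The {\it Levi form} of a real function $S(z,e)$ is the Hermitian matrix $\sL(S):=(\partial_\mu\bar\partial_\nu S)$. At a critical point it is a restriction of the Hermitian extension of the Hessian, so there
\begin{equation} \label{eq:AF}
n_+(\sL(S))\le n_+(\operatorname{Hess}S).
\end{equation}

\begin{lemma} \label{lem:levi}
Let $S$ be a local solution of \eqref{eq:HJ}, where $H$ is plurisubharmonic in $(z,\xi)$. Then $n_+(\sL(S))$ is non-decreasing along the characteristics.
\end{lemma}

\begin{proof}
Put $\sL=\sL(S)$ and $\Psi=(z,\partial_zS)$. Each component of $\bar\partial_\nu\Psi$ is either zero or an entry of the $\nu$-th column of $\sL$. Apply $\partial_\mu\bar\partial_\nu$ to \eqref{eq:HJ}. The terms involving first derivatives of $H$, or undifferentiated $\kappa_m$, combine with the left-hand side to give $\sX\sL$. The Levi form of $H$ contributes the semipositive matrix
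$$
P_{\mu\nu}=\sum_{I,J}H_{I\bar J}\big(\partial_\mu\Psi_I\,\overline{\partial_\nu\Psi_J}+\bar\partial_\nu\Psi_I\,\overline{\bar\partial_\mu\Psi_J}\big).
$$
The terms
$$
\sum_{I,J}H_{IJ}\,\partial_\mu\Psi_I\,\bar\partial_\nu\Psi_J+\sum_m\partial_\mu\kappa_m\,\bar\partial_\nu\partial_{e_m}S
$$
have the form $(C\sL)_{\mu\nu}$ for a smooth matrix $C$. The remaining terms are their adjoints, or multiples of $\partial_eS$. Thus $\dot\sL=P+C\sL+\sL C^*$ along a characteristic. If $g$ is an invertible solution of $\dot g=-gC$, then $g\sL g^*$ has derivative $gPg^*\ge0$.
\end{proof}

\begin{setup} \label{setup:N}
Let $\pi_1(M)$ act holomorphically on a complex manifold $W$, and let
$$
p:N:=(W\times\tilde M)/\pi_1(M)\to M
$$
be the associated flat bundle. The images of the sets $\{w\}\times\tilde M$ are called {\it leaves}. We consider a compact analytic set $\Sigma\subset N$ of one of two kinds:
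\begin{enumerate}[(i)]
\item $W$ is a point, and $\Sigma$ is a non-empty proper analytic subset of $N=M$;
\item $\Sigma$ is the image of a holomorphic section of $p$, and is not a leaf.
\end{enumerate}
Put $r:=\dim N-\dim\Sigma$. Let $\Sigma'$ be the union of the singular locus of $\Sigma$ and of its components of non-maximal dimension. Fix a continuous function $\lambda:N\to[-\infty,0]$ that equals $-\infty$ exactly on $\Sigma'$, is smooth elsewhere, and satisfies $\ddb\lambda\ge-\frac12p^*\omega$ \cite[Lemma 2.1]{DP04}. If $\Sigma'$ is empty we take $\lambda=0$.
\end{setup}

\begin{theorem} \label{thm:negative}
In the situation of Setup \ref{setup:N}, assume that $Z_M$ is weakly $1$-complete. Let $U$ be a neighbourhood of $\Sigma$. Then there is no smooth function $\varphi$ on $U\setminus\Sigma$ which tends to $-\infty$ along $\Sigma$ and satisfies everywhere
$$
n_+(\ddb\varphi-2p^*\omega)\ge r+1 .
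$$
\end{theorem}

\begin{proof}
Assume that $\varphi$ exists. Shrinking $U$ and adding a constant, we may suppose that $\varphi$ is smooth on $N\setminus\Sigma$, constant outside a compact set, and that $\{\varphi\le1\}$ is a compact subset of $U$. Fix a smooth convex function $\chi$ on $\R$ with $\chi(t)=0$ for $t\le-1$ and $\chi(t)=t$ for $t\ge1$. For a function $v$ we write
$$
[v]_k:=\chi(v+k)-k\ \ge\ v .
$$
Let $\rho\ge0$ be a smooth function on $N$ with zero set $\Sigma$, constant outside a compact set, and comparable to the squared distance to $\Sigma$ near each point of $\Sigma\setminus\Sigma'$.

{\em Step 1. The Hamiltonian.} Choose $y_0\in\Sigma\setminus\Sigma'$ and a compactly supported real vector field $X$, tangent to the leaves, whose flow $g_t$ satisfies $g_1(y_0)\notin\Sigma$. Restricting covectors to the leaves defines a map $T^*N\to T^*M=Z_M$, where we use Setup \ref{setup:Z} with $\omega_0=\omega$. Let $H$ be the pull-back of a smooth plurisubharmonic exhaustion. Composing with a convex non-decreasing function, we arrange that
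$$
H\ge0,\qquad H=0\ \text{ on the graph of } d[\varphi]_0,\qquad H(\eta)\ge\eta(X)-C_0
$$
for some constant $C_0$. The flow of $H$ is complete, since it lifts the flow of a proper function on $T^*M$ along the leaves, and the leaves are coverings of $M$.

{\em Step 2. A family of generating functions.} For constants $L,L'>0$ and $0\le a\le 1$ put
$$
\varphi_a:=[\varphi]_{L'a},\qquad G_a:=e^{L'a}\rho-[\lambda]_{La}.
$$
These functions are smooth on $N$. Consider the trajectories of $H$, for $0\le t\le1$, that start on the graph of some $d\varphi_a$. Those starting over $\{\varphi\ge1\}$ are constant, because $H$ attains its minimum there. The others stay in a compact set, and we cut off $H$ outside a neighbourhood of it. Let $Q=N$ if $N$ is compact. Otherwise let $Q$ be the double of a sufficiently large compact domain in $N$, and extend $\varphi_a,G_a$ by constants and $X,H$ by zero.

Regard $a$ as a coordinate on a circle, and apply Theorem \ref{thm:sikorav} on $Q\times S^1$ to a smooth extension of $\varphi_a(y)$ and to the pull-back of $H$, again cut off away from the trajectories. We get $S(t,a,y,e)$ with $S(0,a,y,e)=\varphi_a(y)+q(e)$. Both $a$ and $\partial_aS$ are constant along characteristics. Put
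$$
F_a(y,e):=S(1,a,y,e)-G_a(y).
$$

We claim that
\begin{equation} \label{eq:bound}
c(F_1)-c(F_0)\ge-C,\qquad\text{with $C>0$ independent of $L$ and $L'$.}
\end{equation}
For $a=0$ both $H$ and $dH$ vanish on the trajectories, so $S$ and $y$ are constant along the characteristics. Hence $c(F_0)\le\max(\varphi_0-G_0)$. For $a=1$ consider the family $S(t,1,g_{1-t}(y),e)-G_1(y)$. Its $t$-derivative at a critical point has the form $H(\eta)-\eta(X)\ge-C_0$. By Lemma \ref{lem:minimax},
$$
c(F_1)\ge\max(\varphi_1\circ g_1-G_1)-C_0\ge\varphi(g_1(y_0))+\lambda(y_0)-C_0 .
$$
This proves \eqref{eq:bound}.

{\em Step 3. Locating a critical point.} By \eqref{eq:bound} and Lemma \ref{lem:minimax}, some $F_a$ has a critical point $(y,e)$ with $n_+(\operatorname{Hess}F_a)\le n_+(q)$ and $\partial_aF_a\ge-C$. Let $(y^-,0)$ be the initial point of the characteristic ending at $(y,e)$. Since $\partial_aS$ is constant along it, the second inequality reads
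$$
L'\big(1-\chi'(\varphi(y^-)+L'a)\big)+L'e^{L'a}\rho(y)+L\big(1-\chi'(\lambda(y)+La)\big)\le C .
$$
All three terms are non-negative. Fix $L>C$ and let $L'\ge 2C$. Then
\begin{equation} \label{eq:locate}
\lambda(y)\ge-L-1,\qquad e^{L'a}\rho(y)\le C/L',\qquad \chi'(\varphi(y^-)+L'a)\ge\tfrac12 .
\end{equation}
As $L'\to\infty$, the point $y$ approaches the fixed compact subset $\Sigma\cap\{\lambda\ge-L-1\}$ of $\Sigma\setminus\Sigma'$. Cover this subset by finitely many charts $(z',z'')$ in which $\Sigma=\{z''=0\}$. In the $z'$-directions $\ddb\rho=O(|z''|^2)=O(\rho)$, while $p^*\omega$ is positive definite. In these directions we therefore have
$$
\ddb G_a-p^*\omega\le O(1/L')-\tfrac12p^*\omega<0
$$
at $y$, once $L'$ is large. Consequently
\begin{equation} \label{eq:end}
n_+(\ddb G_a-p^*\omega)\le r\quad\text{at } y .
\end{equation}
For large $L'$ we also have $\varphi(y)<1$. Then $\varphi(y^-)<1$, since otherwise the trajectory would be constant. Thus $y^-\in U$, and $y^-\notin\Sigma$ by \eqref{eq:locate}. The last inequality in \eqref{eq:locate} and the convexity of $\chi$ give $\ddb\varphi_a-p^*\omega\ge\chi'\cdot(\ddb\varphi-2p^*\omega)$ at $y^-$. Hence
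\begin{equation} \label{eq:start}
n_+(\ddb\varphi_a-p^*\omega)\ge r+1\quad\text{at } y^- .
\end{equation}

{\em Step 4. Conclusion.} Locally write $\omega=\ddb\varrho$. By Setup \ref{setup:Z}, near our characteristic the function $S-\varrho\circ p$ solves an equation \eqref{eq:HJ} with a plurisubharmonic Hamiltonian. By Lemma \ref{lem:levi}, the number $n_+(\sL(S)-p^*\omega)$ does not decrease along the characteristic. At $t=0$ it is at least $n_+(q)+r+1$ by \eqref{eq:start}. At $t=1$ we have
$$
\sL(S)-p^*\omega=\sL(F_a)+(\ddb G_a-p^*\omega),
$$
so it is at most $n_+(q)+r$ by \eqref{eq:AF} and \eqref{eq:end}. This is a contradiction.
\end{proof}

\begin{corollary} \label{cor:normal}
Assume that $Z_M$ is weakly $1$-complete. In case {\rm(ii)} of Setup \ref{setup:N}, let $E$ be the normal bundle of $\Sigma$, of rank $r$. Then $\sO_{\PP(E^*)}(1)$ has no smooth metric whose curvature form satisfies $n_+\ge r$ everywhere.
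\end{corollary}

\begin{proof}
Suppose it has one. Blow up $\Sigma$, and let $D=\PP(E^*)$ be the exceptional divisor. Extend the dual metric on $\sO(D)|_D$ to $\sO(D)$, and let $s$ be the canonical section of $\sO(D)$. The form $\Theta=\ddb\log|s|^2$ extends smoothly across $D$, and $n_+(\Theta|_{T_D})\ge r$. So $C\Theta-2p^*\omega$ has $r$ positive eigenvalues on $T_D$ for $C\gg0$. Along $D$ the form $\ddb|s|^2$ is semipositive with kernel $T_D$. For $C'\gg0$ the function $\varphi=C\log|s|^2+C'|s|^2$ therefore contradicts Theorem \ref{thm:negative}.
\end{proof}

\subsection{Nef and big classes}

\begin{lemma} \label{lem:qpos}
Let $\Sigma\subsetneq M$ be an analytic set of dimension $d\ge1$, let $\omega'$ be a K\"ahler form on $M$, and let $\gamma$ be a smooth real $(1,1)$-form. Assume that $\int_V\gamma\wedge\omega'^{\,d-1}>0$ for every $d$-dimensional component $V$ of $\Sigma$. Then there is a smooth function $g$ on $M$ with $n_+(\gamma+\ddb g)\ge n-d+1$ along $\Sigma$.
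\end{lemma}

\begin{proof}
Call a form {\it good} at a point if its $\omega'$-trace on every complex $d$-plane at that point is positive. This is an open condition, and it implies $n_+\ge n-d+1$.

For an analytic set $Y$, patch the sums of squared moduli of local generators of its ideal to a function $\rho_Y$. Along $Y$ the form $\ddb\rho_Y$ is semipositive, and its kernel at smooth points is $T_Y$. Since the set of $d$-planes over $Y$ is compact, we obtain:

\smallskip
$(*)$ If $\gamma$ is good along $Y_{\rm sing}$ and has positive trace on all $d$-planes tangent to $Y_{\rm reg}$, then $\gamma+C\,\ddb\rho_Y$ is good along $Y$ for $C\gg0$.
\smallskip

Let $\Sigma'$ and $\lambda$ be as in Setup \ref{setup:N}. As $\dim\Sigma'<d$, we can apply $(*)$ to the iterated singular loci of $\Sigma'$ and then to $\Sigma'$. So we may assume that $\gamma$ is good along $\Sigma'$; by Stokes' theorem the hypothesis is preserved. Let $V^\circ$ be a connected component of $\Sigma\setminus\Sigma'$, let $\tau$ be the trace of $\gamma|_{V^\circ}$, and let $\Delta g$ denote the trace of $\ddb g$ on $V^\circ$. Then $\int\tau>0$, and $\tau>0$ outside a compact set. It suffices to find $g\in C_c^\infty(V^\circ)$ with $\tau+\Delta g>0$, for we can then extend these functions to $M$ with support away from $\Sigma'$ and apply $(*)$ to $\Sigma$.

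If $V^\circ$ is compact, solve the Poisson equation. Otherwise exhaust $V^\circ$ by relatively compact domains $D_j\supset\{\tau\le0\}$, and assume that no $g$ exists. By Hahn--Banach there is a probability measure $\mu_j$ on $\overline{D_j}$ with $\int(\tau+\Delta g)\,d\mu_j\le0$ for all $g\in C_c^\infty(D_j)$. On $D_j$ it has a harmonic density $h_j\ge0$. Since $\tau>0$ on $\partial D_j$, we have $h_j\ne0$ and $\int_{D_j}\tau h_j\le0$. Normalise the $h_j$ at a fixed point. By Harnack's inequality and Fatou's lemma, a subsequence converges to a harmonic function $h>0$ on $V^\circ$ with $\int\tau h\le0$.

The functions $\theta_k=\max(1+\lambda/k,0)$ have compact support in $V^\circ$ and increase to $1$. As $\Delta\lambda$ is bounded below and $V^\circ$ has finite volume, the identity $\int\Delta(\theta_k^2)=0$ gives $\int|d\theta_k|^2=O(1/k)$. The standard inequality $\int\theta_k^2|d\log h|^2\le4\int|d\theta_k|^2$ now shows that $h$ is constant. This contradicts $\int\tau>0$.
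\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}(a)]
Let $\eta$ be a nef and big class that is not K\"ahler, with smooth representative $\theta$. Its non-K\"ahler locus $\Sigma$ is a non-empty proper analytic subset. By \cite[Thm.3.17]{Bou04} there is a function $\varphi_0$, smooth outside $\Sigma$ and tending to $-\infty$ along $\Sigma$, such that $\theta+\ddb\varphi_0\ge2\varepsilon\omega$ with $\varepsilon>0$. By \cite[Thm.1.1]{CT15}, $\Sigma$ is the union of the positive-dimensional subvarieties $Y$ with $\eta^{\dim Y}\cdot Y=0$. In particular $d:=\dim\Sigma\ge1$.

Every $d$-dimensional component $V$ of $\Sigma$ satisfies $\eta^d\cdot V=0$. Otherwise $\eta$ would be nef and big on a desingularisation of $V$, and by the same theorem its non-K\"ahler locus there would be dense. So the polynomial $P(\delta)=(\eta+\delta\alpha)^d\cdot V$ has non-negative coefficients and no constant term. For $\delta>0$ it follows that
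$$
\eta\cdot(\eta+\delta\alpha)^{d-1}\cdot V\le P(\delta)\le\delta P'(\delta)=d\delta\ \alpha\cdot(\eta+\delta\alpha)^{d-1}\cdot V .
$$
If $\delta<\varepsilon/d$, Lemma \ref{lem:qpos} therefore applies to $\gamma=\varepsilon\omega-\theta$ and a K\"ahler form $\omega'\in\eta+\delta\alpha$. With the resulting $g$, the function $\varphi=\frac2\varepsilon(\varphi_0+g)$ satisfies
$$
\ddb\varphi-2\omega\ge\tfrac2\varepsilon(\gamma+\ddb g).
$$
This contradicts Theorem \ref{thm:negative}.

Finally, suppose that $\beta$ is pseudoeffective and not nef. For the least $t>0$ such that $\beta+t\alpha$ is nef, this class is big and not K\"ahler, which we have just excluded.
\end{proof}

\section{Rational curves}

We use Gromov's compactness theorem, and the fact that unobstructed stable maps form a complex orbifold \cite{RRS08}. If all non-constant components of a stable map $g$ of genus zero are free, then $H^1(g^*T_M(-c))=0$ for every smooth point $c$ of its domain. Such a map can be smoothed keeping $g(c)$ fixed, and all nearby rational curves are free.

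\subsection{Non-free curves of minimal degree}

\begin{setup} \label{setup:A}
Let $U$ be a small coordinate ball centred at a point $x\in M$. In Setup \ref{setup:Z} choose $\omega_0$ vanishing on $U$. Let $u(\zeta)$ be a holomorphic map from a disc or from $\C$ to $M$, with values in $U$ outside a compact set. Put
$$
A(u):=\frac1{2\pi}\int\zeta\cdot u^*\omega_0 .
$$
By Stokes' theorem $A$ is holomorphic on holomorphic families of such maps, and
\begin{equation} \label{eq:dA}
dA(v)=\frac i{2\pi}\int\langle a_u,v\rangle\wedge d\zeta
\end{equation}
for a variation $v\in H^0(u^*T_M)$. Replacing $u(\zeta)$ by $u(\zeta+c)$ changes $A$ by $-\frac c{2\pi}\int u^*\omega_0$. Hence a pointed rational curve through $x$ has a parametrisation with marked point $\infty$ and $A=0$, and it is unique up to rescaling $\zeta$.
\end{setup}

The next lemma adapts an argument of Kebekus \cite[Thm.3.3, Thm.3.4]{Keb02}.

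\begin{lemma} \label{lem:kebekus}
Assume that $M$ contains a non-free rational curve, and let $d_0$ be the least $\alpha$-degree of such a curve. Then some point $x$ on a non-free curve of degree $d_0$ has the following property. All non-free curves $f$ of degree $d_0$ with $f(\infty)=x$ are immersive at $\infty$, and up to reparametrisation only finitely many of them have a given tangent direction there.
\end{lemma}

\begin{proof}
Non-free curves of degree $d_0$ are not multiple covers. A limit of them has a non-free component, so it is irreducible by the minimality of $d_0$. Thus, up to reparametrisation, they form a compact complex space. Let $\sU$ be the universal $\PP^1$-bundle over it, with evaluation map $\ev:\sU\to M$.

Fix $x\in\ev(\sU)$, and let $\psi$ be the line bundle on $\sU_x:=\ev^{-1}(x)$ formed by the cotangent lines at the marked points. Parametrise the curves as in Setup \ref{setup:A}, and expand them at $\infty$ as $\sum_{j\ge1}x_{-j}\zeta^{-j}$. The components of $x_{-j}$ are sections of $\psi^{j}$, and together they determine the curve. By compactness, finitely many of them define an injective map from $\sU_x$ to a weighted projective space. So $\sU_x$ is projective and $\psi$ is ample. If $x_{-1}$ has no zero on $\sU_x$, the tangent map $[x_{-1}]$ is therefore finite.

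It remains to find $x$ such that $x_{-1}$ has no zero. Let $Y$ be an irreducible component of $\ev(\sU)$. If there is no such $x$, then some irreducible component $\mathcal K$ of the locus of non-immersive points in $\sU$ maps onto $Y$. Let $\sU'\to\mathcal K$ be the pull-back of the universal bundle. It is irreducible, so $\ev(\sU')=Y$, and $\dim\sU'>\dim Y$.

The bundle $\sU'$ has a tautological section $\sigma_\infty$. Parametrising each fibre so that this section is $\zeta=\infty$, we get a second section
$$
\sigma_1:\quad \zeta=\frac1{d_0}\int\zeta\cdot f^*\omega ,
$$
which is disjoint from $\sigma_\infty$. Since $df(\infty)=0$, Stokes' theorem shows that the integral is unchanged when $\omega$ is replaced by $\omega_0$. So $\sigma_1$ is holomorphic.

Choose a point of $\sU'$ outside $\sigma_\infty\cup\sigma_1$, with image $x'\in Y$. The fibre of $\sU'\to Y$ has positive dimension at this point and is finite over $\sU_{x'}$. Hence it contains a compact curve through the point. Over the normalisation of this curve we obtain a ruled surface with a tautological section $\sigma_0$, where $\sigma_0^2=-\deg\psi<0$, and with disjoint sections $\sigma_\infty,\sigma_1$ different from $\sigma_0$. The difference of two sections has square zero. This gives $\sigma_\infty^2>0$, $\sigma_1^2>0$ and $\sigma_\infty^2+\sigma_1^2=0$, which is absurd.
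\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}(b)}

Assume that $M$ contains a non-free rational curve. Take $x$ and $d_0$ from Lemma \ref{lem:kebekus}, and use Setup \ref{setup:A}. Fix a non-free curve $f$ of degree $d_0$ with $f(\infty)=x$ and $A(f)=0$, scaled so that $f(\zeta)\in U$ for $|\zeta|\ge1$. Let $k\ge1$ be the largest order to which a non-zero section of $f^*\Omega_M$ vanishes at $\infty$, and let $\sigma$ be a section attaining it.

{\em Step 1. A space of discs.} Let $\sD$ be the set of holomorphic maps $u:\{|\zeta|<2\}\to M$ close to $f$ whose Laurent expansion on $1<|\zeta|<2$, in the chart $U$, has the form
$$
u(\zeta)=\sum_{j\le k}x_j\zeta^j,\qquad x_j\in\C^n .
$$
These maps are the sections near $f$ of a submersion onto $\PP^1$. It is obtained by gluing a neighbourhood of the graph of $f$ over $\{|\zeta|<2\}$ to a neighbourhood of the section $f$ of $\sO(k\infty)^{\oplus n}$ over $\{|\zeta|>1\}\cup\{\infty\}$. The normal bundle of the section $u$ is $E_u(k\infty)$, where $E_u$ is the extension of $u^*T_M$ to $\PP^1$ given by the chart $U$. By the choice of $k$ we have $H^1(E_f(k\infty))=0$. So by \cite{Kod62}, $\sD$ is a complex manifold with $T_u\sD=H^0(E_u(k\infty))$.

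Let $\lambda\in\C$ and $p=(p_{-1},\dots,p_k)\in\C^m$, where $m=n(k+2)$. We look for a smooth section $\xi$ of $E_u^*$ with
\begin{equation} \label{eq:xi}
\bar\partial\xi=\lambda a_u,\qquad \xi=\sum_{j=-1}^kp_j\zeta^{-j-1}+O(\zeta^{-k-2})\ \text{ at }\infty .
\end{equation}
The obstruction lies in $H^1(E_u^*(-(k+2)\infty))$, which is Serre dual to $T_u\sD$. By \eqref{eq:dA} and the residue formula, it vanishes if and only if
\begin{equation} \label{eq:crit}
\lambda\,dA+\sum_{j=-1}^kp_j\cdot dx_j=0\quad\text{on }T_u\sD .
\end{equation}
Since $H^0(E_u^*(-(k+2)\infty))=0$, the solution is then unique and depends continuously on $(u,\lambda,p)$. Evaluating \eqref{eq:crit} on $du/d\zeta\in T_u\sD$ gives
\begin{equation} \label{eq:lambda}
\frac{d_0}{2\pi}\,\lambda=\sum_{j=0}^{k-1}(j+1)\,p_j\cdot x_{j+1}.
\end{equation}

{\em Step 2. A Lagrangian variety.} Let $\sC\subset\sD\times\C\times\C^m$ be defined by $A(u)=0$ and \eqref{eq:crit}. Counting equations, all its components have dimension at least $m$. The pair $(f,\sigma)$ defines a point $c_0\in\sC$ with $\lambda=0$.

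We claim that near $c_0$ no other point of $\sC$ has the same coordinates $x_{-1},\dots,x_k$ and $p_{-1},\dots,p_{k-1}$. At such a point $x_j=0$ for $j\ge0$, so $u$ is a rational curve of degree $d_0$ with $u(\infty)=x$, and $\lambda=0$ by \eqref{eq:lambda}. Thus $\xi$ is a holomorphic section of $u^*\Omega_M$ with a zero of order $k$, and $u$ is not free. As $x_{-1}$ and $A$ are fixed, Lemma \ref{lem:kebekus} gives $u=f$. Then $\xi-\sigma$ vanishes to order greater than $k$, so $\xi=\sigma$. This proves the claim.

After shrinking, the map $\sC\to\C^{2m}$ given by $(x_j,p_j)_{-1\le j\le k}$ is therefore finite onto an analytic subset $\Lambda$ of a polydisc. Moreover $p_{k-1}\neq0$ on $\Lambda$, and the projection of $\Lambda$ that forgets $p_k$ has finite fibres. The form $\sum p_j\cdot dx_j=-\lambda\,dA$ vanishes on $\sC$. Hence $\Lambda$ is isotropic, and by the dimension count it is Lagrangian of pure dimension $m$.

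{\em Step 3. Degeneration.} Split the coordinates into
$$
b=(x_{-1},x_0,p_{k-1},p_k),\qquad w=(x_1,\dots,x_k,p_{-1},\dots,p_{k-2}).
$$
At $c_0$ we have $w=0$. Let $s\in\C$ act on $w$ with weight $j$ on $x_j$ and weight $k-1-j$ on $p_j$. For $s\ne0$ put $\Lambda_s=\{(b,w):(b,s\cdot w)\in\Lambda\}$, and let $\Lambda_0$ be the fibre over $s=0$ of the closure of this family. It is analytic of pure dimension $m$. If $Y=\{b:(b,0)\in\Lambda\}$, then
$$
Y\times\{0\}\subset\Lambda_0\subset Y\times\C^{2nk}.
$$
The variety $\Lambda_s$ is Lagrangian for the form
$$
\sum_{j=0}^{k-1}dp_j\wedge dx_j+s\,(dp_{-1}\wedge dx_{-1}+dp_k\wedge dx_k),
$$
so it is coisotropic for the bivector
$$
\pi_s=\partial_{p_{-1}}\wedge\partial_{x_{-1}}+\partial_{p_k}\wedge\partial_{x_k}+s\sum_{j=0}^{k-1}\partial_{p_j}\wedge\partial_{x_j}.
$$
The normalisation of the total family is smooth at the general points of $\{s=0\}$, and there $s$ is a power of a local coordinate. So the tangent space of $\Lambda_0$ at a general point of any component is a limit of tangent spaces of the $\Lambda_s$. Consequently $\Lambda_0$ is coisotropic for $\pi_0$.

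Choose a smooth point $b\in Y$ at which the projection forgetting $p_k$ is immersive. The vector $p_{k-1}\cdot\partial_{p_k}$ is not tangent to $Y$ at $b$. So there is a holomorphic function $h$ near $b$, vanishing on $Y$, with $p_{k-1}\cdot\partial h/\partial p_k\ne0$ at $b$. Since $h$ vanishes on $\Lambda_0$, its $\pi_0$-Hamiltonian vector field
$$
\frac{\partial h}{\partial p_k}\cdot\partial_{x_k}-\frac{\partial h}{\partial x_{-1}}\cdot\partial_{p_{-1}}
$$
is tangent to $\Lambda_0$. Its flow translates $w$ and fixes $b$. It takes $(b,0)$ to a point $(b,w)\in\Lambda_0$ with
\begin{equation} \label{eq:point}
x_1=\dots=x_{k-1}=0,\qquad p_{k-1}\cdot x_k\ne0 .
\end{equation}

{\em Step 4. The maximum principle fails.} Choose $s_\nu\to0$, $s_\nu\ne0$, and $(b_\nu,w_\nu)\in\Lambda_{s_\nu}$ converging to $(b,w)$. Lift $(b_\nu,s_\nu\cdot w_\nu)$ to points of $\sC$, with associated $u_\nu,\lambda_\nu,\xi_\nu$. These points stay in a compact set, so the $\xi_\nu$ are uniformly bounded. By \eqref{eq:lambda} and \eqref{eq:point}, the quotient $\lambda_\nu/s_\nu^k$ has a non-zero limit.

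Put $R_\nu=\varepsilon/|s_\nu|$. The coefficients of $u_\nu$ satisfy $x_j=O(|s_\nu|^j)$ for $j\ge1$. So for small $\varepsilon>0$ and large $\nu$, the Laurent series of $u_\nu$ maps the circle $|\zeta|=R_\nu$ into a fixed compact subset of $U$. By the maximum principle it maps $\frac32\le|\zeta|\le R_\nu$ into the ball $U$, and thus extends $u_\nu$ to the disc $|\zeta|\le R_\nu$. By \eqref{eq:xi}, the pair $(u_\nu,\xi_\nu/\lambda_\nu)$ is a holomorphic map from this disc to $Z_M$.

We have $p_j=O(|s_\nu|^{k-1-j})$ for $j\le k-1$. Hence on $|\zeta|=R_\nu$,
$$
\xi_\nu=\sum_{j=-1}^{k-1}p_j\zeta^{-j-1}+O(|\zeta|^{-k-1})=O(|s_\nu|^k).
$$
So the boundaries of our discs stay in a compact subset of $Z_M$. On the other hand the Laurent coefficient $p_{k-1}/\lambda_\nu$ of $\xi_\nu/\lambda_\nu$ tends to infinity, so the discs themselves do not stay in any compact set. This is impossible in a weakly $1$-complete manifold. \qed

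\subsection{The rational quotient}

\begin{proposition} \label{prop:quotient}
Let $M$ be a compact K\"ahler manifold on which every rational curve is free. Then there is a holomorphic submersion $f:M\to B$ onto a compact K\"ahler manifold without rational curves, whose fibres are rationally connected projective manifolds on which every rational curve is free.
\end{proposition}

\begin{proof}
We may assume that $M$ contains a rational curve. For a rational curve $g$, the ample part $(g^*T_M)^+$ of $g^*T_M$ has rank $n-h^0(g^*\Omega_M)$. Let $m$ be the largest such rank. Take a connected component of the space of two-pointed stable maps of genus zero that contains a curve of rank $m$. It is a compact orbifold, $\ev_1$ and $\ev_2$ are submersions, and the maps with smooth domain are dense in every fibre of $\ev_1$. At such a map $g$, the differential of $\ev_2$ along this fibre has image $(g^*T_M)^+$ at the second marked point. Hence the image $R\subset M\times M$ of $(\ev_1,\ev_2)$ is irreducible of dimension $n+m$. All its fibres $R_x$ have dimension at least $m$, so every $x\in M$ lies on a curve $g$ of rank $m$. Let $\sF_x\subset T_{M,x}$ be the ample part of $g$ at the marked point.

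Let $h$ be any pointed rational curve through $x$. The sections of $\Omega_M$ on the nodal curve $g\cup h$ correspond to the covectors at $x$ that annihilate both ample parts. Smoothing $g\cup h$ shows, by semicontinuity, that they form a space of dimension at least $n-m$. So $\sF_x$ contains the ample part of $h$. Thus $\sF_x$ is independent of $g$, and deforming $g$ shows that the $\sF_x$ form a holomorphic subbundle $\sF$. Every rational curve is tangent to $\sF$.

Near a curve of rank $m$, the fibres of $\ev_1$ are mapped by $\ev_2$ onto $m$-dimensional integral manifolds of $\sF$, and these cover an open set. So $\sF$ is integrable. The analytic set $R_x$ lies in the leaf through $x$ and contains an open part of it, so it equals this leaf. Thus the leaves are compact. Each contains a rational curve on which its tangent bundle is ample. It therefore has no holomorphic $2$-forms, and is projective, rationally connected and simply connected. By Reeb stability the leaves are the fibres of a submersion $f:M\to B$, and $f_*\omega^{m+1}$ is a K\"ahler form on $B$.

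For a rational curve $h$ in a fibre, the surjection from the nef bundle $h^*T_M$ onto the trivial bundle $h^*f^*T_B$ splits, so $h$ is free in the fibre. Suppose that $B$ contains a rational curve. Then $M\times_B\PP^1$ is K\"ahler without holomorphic $2$-forms, hence projective, and it has a section by \cite{GHS03}. This gives a rational curve in $M$ that is not tangent to $\sF$, a contradiction.
\end{proof}

\section{The base of the rational quotient}

For a Lie algebra $\fh\subset\mathfrak{gl}(V)$, the first prolongation is
$$
\fh^{(1)}:=\{a\in\operatorname{Hom}(V,\fh)\ :\ a(v)w=a(w)v\}=(V^*\otimes\fh)\cap(S^2V^*\otimes V).
$$
The following lemma takes the place of the Cartan--Kobayashi--Nagano classification of linear Lie algebras with non-zero prolongation.

\begin{lemma} \label{lem:prolong}
Let $\fh\subset\mathfrak{gl}(V)$ be complex semisimple and spanned by the elements $a(w)$ with $a\in\fh^{(1)}$, $w\in V$. Write $V=V^\fh\oplus V_1$ as $\fh$-modules. Then every $\fh$-invariant polynomial on $V_1$ is constant.
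\end{lemma}

\begin{proof}
Let $P$ be a non-constant homogeneous invariant of $V_1$, viewed as a polynomial on $V$. Let $\Pi$ be the span of $P$ and of its derivatives of all orders. The polynomial vector fields on $V$ whose Jacobian takes values in $\fh$ form a graded Lie algebra. It contains the constant fields $\partial_w$ in degree $-1$ and the fields $X_a(v)=a(v)v$ in degree $1$, and its part of degree $0$ is $\fh$. We have $X_aP=0$, and $[\partial_w,X_a]$ is the linear field $2a(w)$. By induction on the order of the derivatives, $\Pi$ is stable under $\partial_w$, $\fh$ and $X_a$.

These operators generate a graded Lie algebra $\fg\subset\End\Pi$, in which $\fg_0=[\fg_{-1},\fg_1]$ is the image of $\fh$. The radical of $\fg$ is graded. On the semisimple quotient the grading is given by the bracket with an element that is central in degree $0$. The part of degree $0$ is a quotient of $\fh$, so this element vanishes. Hence the radical contains $\fg_{\pm1}$, and therefore $\fg_0$. Being solvable and semisimple, $\fg_0$ is zero. So all derivatives of $P$ are invariant. One of them is a non-zero linear form on $V_1$, a contradiction.
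\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}(c)]
By (b) we have the fibration $f:M\to B$ of Proposition \ref{prop:quotient}, with fibres of dimension $m$. We must show that $B$ is an \'etale quotient of a torus. Let $b=\dim B>0$.

{\em Step 1. Splitting the tangent bundle.} As $B$ is not uniruled, $K_B$ is pseudoeffective \cite[Thm.1.1]{Ou25}. So $f^*K_B$ is nef by (a). The classes $f_*((f^*K_B+\varepsilon\alpha)\cdot\alpha^m)$ are K\"ahler for $\varepsilon>0$, hence $K_B$ is nef. By Enoki's theorem (see \cite[Thm.C]{Gue16}) we then have $c_1(\sE)\cdot\beta^{b-1}\le0$ for all subsheaves $\sE\subset T_B$ and all K\"ahler classes $\beta$. If equality holds for one $\beta$, then differentiating in $\beta$ and using the hard Lefschetz theorem gives $c_1(\sE)=0$. On a compact K\"ahler manifold with pseudoeffective canonical class, a saturated subsheaf of the tangent bundle with $c_1=0$ is an integrable direct summand \cite[Thm.5.2]{LPT18}. Fixing a K\"ahler metric on $B$, we obtain:

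\smallskip
$(\dagger)$ Every saturated subsheaf of $T_B$ of degree zero has $c_1=0$ and is an integrable direct summand. The same holds on finite \'etale covers of $B$.
\smallskip

It follows that $T_B=\sF\oplus\sG$, where $\sF$ is polystable of degree zero and all non-zero subsheaves of $\sG$ have negative degree. Either summand may vanish. By \cite{UY86}, $\sF$ has a Hermitian metric with zero mean curvature. By \cite[Thm.1.4]{LZZ21}, the condition on the subsheaves of $\sG$ gives a Hermitian metric with negative definite mean curvature. Denote by $R$ the curvature of the direct sum.

{\em Step 2. The holonomy of $\sF$.} Let $V$ be a fibre of $\sF$, and let $\fh\subset\mathfrak{gl}(V)$ be the complexified holonomy algebra, which is reductive. Holonomy-invariant subspaces of tensor spaces of $V$ define holomorphic direct summands of the corresponding bundles, and we denote them by the same letters. The form $R_\sF$ is closed and primitive, hence harmonic, and so are its images under parallel maps. By the Ambrose--Singer theorem, the parallel transports of its values span $\fh$.

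On a finite \'etale cover, the weight spaces of the centre of $\fh$ are holonomy-invariant. They define summands of degree zero, which have $c_1=0$ by $(\dagger)$. The trace of $R_\sF$ on each of them is harmonic and exact, so it vanishes. Thus $\fh$ is traceless on each weight space, and therefore semisimple.

The Atiyah class of $T_B$ lies in $H^1(B,S^2\Omega_B\otimes T_B)$, because it can be computed from local torsion-free connections. It is also the sum of the Atiyah classes of $\sF$ and $\sG$. Hence $[R_\sF]$ lies both in $H^1(B,S^2\sF^*\otimes\sF)$ and in $H^1(B,\sF^*\otimes\fh)$. Exact sequences of parallel maps split, so $[R_\sF]\in H^1(B,\fh^{(1)})$. Let $\fh'\subset\fh$ be the span of the values of the elements of $\fh^{(1)}$. The image of $R_\sF$ with values in $\fh/\fh'$ is harmonic and $\bar\partial$-exact, so it vanishes. Therefore $\fh'=\fh$, and Lemma \ref{lem:prolong} applies. Let $\sF=\sF_0\oplus\sF_1$ be the decomposition corresponding to $V=V^\fh\oplus V_1$.

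{\em Step 3. A flat bundle.} The bundle $\sF_0$ is unitary flat, say of rank $s$, and integrable by $(\dagger)$. A parallel frame on the universal cover $\tilde B$ consists of bounded, hence complete, holomorphic vector fields. The projection $T_B\to\sF_0$ is a holomorphic $1$-form with values in a unitary local system, so it is closed. It follows that the vector fields commute, and that a primitive $\tilde B\to\C^s$ of this form is equivariant for the resulting action of $\C^s$. So $\tilde B\simeq\C^s\times W$, where $W$ is the space of leaves of $\sF_0$, and $\pi_1(B)$ acts on $W$.

Put $\sE:=\sF_1\oplus\sG$. If $\sE=0$, then $\pi_1(B)$ acts on $\tilde B=\C^b$ by unitary affine maps, and we conclude by Bieberbach's theorem. So assume that $\sE$ has rank $r>0$. The graph of $\tilde M\to\tilde B\to W$ descends to a section $\Sigma$ as in Setup \ref{setup:N}(ii), with normal bundle $f^*\sE$. Since $f$ is a submersion, Corollary \ref{cor:normal} yields a contradiction once we find a metric on $\sO_{\PP(\sE^*)}(1)$ whose curvature satisfies $n_+\ge r$ everywhere.

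{\em Step 4. The metric.} For a unit vector $v\in\sE$ put $R_v:=-i\langle Rv,v\rangle$, a real $(1,1)$-form at a point of $B$. At $[v]$, the curvature form $\Theta$ of the metric induced by $\sE$ is the direct sum of the Fubini--Study form, of rank $r-1$, and of $R_v$ on the horizontal space. The trace of $R_v$ is non-negative, and positive unless $v\in\sF_1$. Hence $n_+(\Theta)\ge r$ outside the compact set
$$
\Xi:=\{[v]\ :\ v\in\sF_1,\ R_v=0\}.
$$

We regard a Hermitian endomorphism $g$ of $S^2\sF_1$ as the function $g(v)=\langle gv^2,v^2\rangle$ of a unit vector $v\in\sF_1$. The function $\kappa(v)=|R_v|^2$ is of this form. By elliptic theory we can write $\kappa=\kappa_0+\nabla^*\nabla g$ with $\kappa_0$ parallel. Here $\kappa_0(v)$ is the mean value of $\kappa$ over the closure of the set of parallel transports of $v$. If $\kappa_0(v)=0$, then $\langle\fh v,v\rangle=0$ by the Ambrose--Singer theorem. By Kempf--Ness \cite{KN79} the orbit of $v$ under the semisimple group with Lie algebra $\fh$ is then closed, so an invariant polynomial on $V_1$ separates it from $0$. This contradicts Lemma \ref{lem:prolong}. Hence $\kappa_0(v)>0$ for all $v$.

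Since $\sF_1$ has zero mean curvature, a computation in a normal frame shows that the horizontal trace of $\ddb g$ is a positive multiple of $-(\nabla^*\nabla g)(v)=\kappa_0(v)-\kappa(v)$. So it is positive on $\Xi$. Extend $g$ smoothly from $\PP(\sF_1^*)$ to $\PP(\sE^*)$. This does not change the horizontal trace on $\Xi$, because $\sF_1$ is parallel in $\sE$.

Now consider $\Theta+\varepsilon\,\ddb g$ for small $\varepsilon>0$. Its vertical block is positive definite. On a fixed neighbourhood of $\Xi$, the Schur complement of this block has trace at least $c\varepsilon-O(\varepsilon^2)$ with $c>0$, so $n_+\ge r$ there. Outside this neighbourhood the same holds by compactness. This is the required contradiction.
\end{proof}

\section{Flag bundles over tori} \label{sec:flag}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A Fano manifold with nef tangent bundle is rational homogeneous by Theorem \ref{thm:JL}, so its tangent bundle is big. Hence (1) implies (2) by \cite[Thm.0.2]{Mul22}. Clearly (2) implies (3).

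Assume (3). Nefness can be checked on a finite \'etale cover. By Theorems \ref{thm:structure}(c) and \ref{thm:JL} we may thus assume that there is a submersion $f:M\to B$ onto a torus of dimension $b$, with rational homogeneous fibres of dimension $m$. We may also assume $b,m\ge1$. Rational homogeneous manifolds are rigid, so $f$ is a fibre bundle. Let $F$ be its fibre. The structure group $\Aut(F)$ is a linear algebraic group with semisimple identity component.

{\em Step 1. The line bundle $L:=-K_M=-K_{M/B}$ is nef.} Put $\ell=c_1(L)$. The class $f_*(\ell^{m+1})$ is a real characteristic class of degree two for the group $\Aut(F)$. By semisimplicity it is zero. Fix a K\"ahler class $\beta$ on $B$. As $L$ is relatively ample, $\ell+tf^*\beta$ is K\"ahler for $t\gg0$. If $\ell$ is not nef, there is a $t>0$ such that $\eta:=\ell+tf^*\beta$ is nef but not K\"ahler. Then
$$
f_*(\eta^{m+1})=c\beta,\qquad c=(m+1)\,t\,(\ell^m\cdot F)>0 .
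$$
On $M^b$, with projections $p_1,\dots,p_b$, put $\delta_j:=f\circ p_j-f\circ p_1:M^b\to B$, and consider the nef class
$$
\vartheta:=\sum_{j=1}^bp_j^*\eta+\sum_{j=2}^b\delta_j^*\beta .
$$
The fibre of the submersion $(\delta_2,\dots,\delta_b)$ over the origin is $M\times_B\dots\times_BM$. All summands of $\vartheta$ are nef, so
$$
\vartheta^{\,b(m+b)}\ \ge\ \prod_{j=1}^bp_j^*\eta^{m+1}\cdot\prod_{j=2}^b\delta_j^*\beta^b\ =\ (\beta^b)^{b-1}\,(c\beta)^b\ >\ 0 .
$$
Hence $\vartheta$ is big \cite[Thm.2.12]{DP04}. By Theorem \ref{thm:structure}(a), applied to $M^b$, it is K\"ahler. But its restriction to the diagonal is $b\eta$, a contradiction.

{\em Step 2. The tangent bundle is nef.} Choose a K\"ahler form $\omega_B\in\beta$. By Step 1, for every $\varepsilon>0$ the bundle $L^2$ has a metric with curvature at least $-\varepsilon f^*\omega_B$. By Berndtsson's theorem \cite[Thm.1.2]{Ber09}, the direct image of $K_{M/B}$ twisted by a semipositive line bundle is Nakano semipositive. Applying this over small balls in $B$, we see that
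$$
\sE:=f_*L=f_*(K_{M/B}\otimes L^2)
$$
has a metric with curvature at least $-\varepsilon\omega_B\otimes\mathrm{id}$. So $\sE$ is nef. As in Step 1, the characteristic class $c_1(\sE)$ vanishes. Therefore $\sE^*$ and $\End\sE$ are nef as well.

Since $-K_F$ is very ample, the Lie algebra $H^0(F,T_F)$ embeds in $\End H^0(F,-K_F)$. It is a direct summand as a representation of the reductive group $\Aut(F)$. So $f_*T_{M/B}$ is a direct summand of $\End\sE$, and is nef. As $F$ is homogeneous, $T_{M/B}$ is a quotient of $f^*f_*T_{M/B}$, and is nef too. Finally $T_M$ is an extension of the trivial bundle $f^*T_B$ by $T_{M/B}$, so it is nef.
\end{proof}

\end{document}
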